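\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{Critical metrics for log-determinant functionals on six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the regularized determinants of the conformal Laplacian and of the squared Dirac operator in a conformal class of a closed six-manifold. Their critical points solve quasilinear Liouville equations of order six. We prove that blow-up is quantized. We deduce that a critical metric exists unless the conformal invariant $\zeta(0)$ is a positive integer multiple of its value on the round sphere, and that a global extremum exists when the ratio of the two is less than one. The operator is assumed invertible, but no condition is placed on curvature or topology. The main tool is a monotonicity inequality with respect to conical metrics.
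\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 35G20, 35B44, 35J35, 58J52}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold and let $A_g$ be an invertible self-adjoint operator of Laplace type, with eigenvalues $\lambda_j$. The series $\zeta_A(s)=\sum_j|\lambda_j|^{-s}$ has a meromorphic continuation which is regular at the origin, and following Ray and Singer \cite{RS} one sets $\det A_g=e^{-\zeta_A'(0)}$. When $A$ is conformally covariant, the variation of $\log\det A$ in a conformal class is local. It is then natural to ask whether the determinant selects a distinguished metric in the class.

On surfaces the variation was computed by Polyakov \cite{Pol}, and Osgood, Phillips and Sarnak \cite{OPS} showed that the extremals are the metrics of constant curvature. In dimension four the formula is due to Branson and {\O}rsted \cite{BO3}. Extremals were found on the sphere by Branson, Chang and Yang \cite{BCY}, and by Chang and Yang \cite{CY} whenever a conformal invariant lies below its spherical value; see \cite{Case} for Einstein manifolds. Above that value the functional is unbounded. Djadli and Malchiodi \cite{DM} found saddle points for its semilinear part, the $Q$-curvature functional, using the compactness results of \cite{DR,Mal}. Esposito and Malchiodi \cite{EM} then treated the full quasilinear problem. They proved quantization of blow-up, and existence of critical metrics unless the invariant is a positive integer multiple of the spherical one.

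Much less is known in higher dimensions. The $Q$-curvature equation, which stays semilinear, has been analysed in \cite{Mar,Nd}. For determinants, Branson \cite{Br} computed the Polyakov formula on $\mathbb S^6$ and proved that the round metric is extremal there, and local results at round spheres appear in \cite{Mo}. To our knowledge no existence theorem for a general conformal class is available in an even dimension larger than four. In this paper we prove the six-dimensional counterparts of the theorems of both \cite{CY} and \cite{EM}.

\medskip

From now on $\dim M=6$, and $A$ is either the conformal Laplacian $L=-\D+\frac15R$ or, if $M$ is spin, the square $D^2$ of the Dirac operator. We assume that $A$ has trivial kernel, a conformally invariant condition. Let $a_6$ be the coefficient of $t^0$ in the expansion of the fibre trace of the heat kernel of $A$ on the diagonal. It is a natural curvature polynomial of weight six \cite{Gi}. By \cite{BO1,BO2}, the number $\zeta_A(0)=\int a_6\,dv$ is a conformal invariant and
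\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}\log\det A_{e^{2t\varphi}g}=-2\int\varphi\,a_6\,dv_g .
\end{equation}
The critical metrics at fixed volume are therefore those with constant $a_6$. We put
\[
U_g=\pm\,3\cdot 7!\,(4\pi)^3a_6,\qquad \kappa=\int U_g\,dv_g,\qquad \cN(w)=e^{6w}U_{e^{2w}g}-U_g ,
\]
with the upper sign for $L$ and the lower sign for $D^2$. A metric $e^{2w}g$ of unit volume is critical if and only if
\begin{equation}\label{EL}
\cN(w)+U_g=\kappa\,e^{6w}.
\end{equation}

We need the explicit form of $U$ only for locally conformally flat metrics, where it is given by Branson's formula \cite{Br}. Let $\sP$ be the Schouten tensor, $J$ its trace, and $Q=\D^2J+\dots$ the $Q$-curvature. Thus $e^{6w}Q_{e^{2w}g}=Q_g+P_6w$, where $P_6=-\D^3+\dots$ is the critical GJMS operator. For such metrics
\begin{equation}\label{Branson}
\int\varphi\,U\,dv=2\g_1\int\varphi\,Q\,dv+\frac{d}{dt}\Big|_{t=0}\int\big(\g_2|\n J|^2+\g_3J^3-\g_4J|\sP|^2\big)dv\,\Big|_{e^{2t\varphi}g},
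\end{equation}
where
\[
(\g_1,\g_2,\g_3,\g_4)=(5,13,34,32)\ \text{ for }L,\qquad (\g_1,\g_2,\g_3,\g_4)=(191,169,526,584)\ \text{ for }D^2 .
\]
On the round sphere $\kappa$ equals $\kappa_0:=256\pi^3\g_1$. In spectral terms,
\[
\frac{\kappa}{\kappa_0}=756\,\zeta_L(0)\ \text{ for }L,\qquad \frac{\kappa}{\kappa_0}=-\frac{3780}{191}\,\zeta_{D^2}(0)\ \text{ for }D^2 .
\]

Our first result describes how compactness can fail.

\begin{thm}\label{t:quant}
Let $(M,g)$ be a closed six-manifold and let $w_n$ be smooth solutions of
\[
\cN(w_n)+f_n=\kappa_ne^{6w_n},\qquad \int e^{6w_n}dv=1,\qquad \kappa_n=\int f_n\,dv,
\]
where $f_n$ converges in $C^\infty(M)$. Along a subsequence, one of the following holds:
\begin{itemize}
\item[i)] $w_n$ converges in $C^\infty(M)$;
\item[ii)] $\max_Mw_n\to+\infty$, and there are $l\ge1$ points $x^1,\dots,x^l$, not necessarily distinct, such that
$\kappa_ne^{6w_n}\rightharpoonup\kappa_0\sum_{j=1}^l\delta_{x^j}$ as measures.
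\end{itemize}
In particular, i) holds if $\lim_n\kappa_n$ is not a positive integer multiple of $\kappa_0$.
\end{thm}

It leads to our main theorem.

\begin{thm}\label{t:ex}
Let $(M,g)$ be a closed six-manifold and let $A=L$ or $A=D^2$ have trivial kernel. Suppose that $\kappa/\kappa_0$ is not a positive integer. Then $[g]$ contains a smooth critical metric of $\det A$, and the set of those of unit volume is compact in $C^\infty$.

If $\kappa<\kappa_0$, then among the conformal metrics of unit volume $\det L$ attains its maximum, respectively $\det D^2$ attains its minimum.
\end{thm}

\begin{rem}
For locally conformally flat manifolds $\kappa/\kappa_0=\chi(M)/2$. So, for invertible $A$, an extremal exists whenever $\chi(M)\le1$, as happens for hyperbolic six-manifolds. On products of $\mathbb S^2$ with hyperbolic four-manifolds $\kappa$ can be arbitrarily large. When $\kappa>\kappa_0$ the extremum in Theorem \ref{t:ex} does not exist, by Lemma \ref{l:test}.
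\end{rem}

The analysis in \cite{EM} rests on the monotonicity of the principal part of the operator. From it the authors obtain a theory for measure data and the logarithmic behaviour of fundamental solutions. In dimension six this monotonicity fails for $L$ (Remark \ref{r:nonconvex}). We show that it survives when one of the two functions being compared is a cone $s\log|y|$, for every slope $s$. This is Proposition \ref{p:mon}, the core of the paper.

In Section \ref{s:str} we compute the Lagrangian on $\R^6$ and on the cylinder. In Section \ref{s:mon} we prove the monotonicity inequality, and from it a bound on the energy between two level sets of a solution. In Section \ref{s:fund} we classify fundamental solutions and compute the mass of entire solutions. This gives Theorem \ref{t:quant} in Section \ref{s:blow}, with no need for BMO estimates, $\e$-regularity or a classification of the bubbles. Theorem \ref{t:ex} is proved in Section \ref{s:ex} by the scheme of \cite{DM,EM}. An appendix contains two polynomial inequalities and a regularity result.

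We leave open the resonant case, as well as operators with a kernel. The four-dimensional problem with coefficients of opposite signs \cite{GM,EM} is not addressed here.

\medskip

\noindent{\bf Notation.} Volume elements are omitted, and integrals with no domain are over the whole space. We write $\ov w$ for the mean of $w$, and
\[
E(w)=|\n^3w|^2+|\n^2w|^3+|\n w|^6 .
\]
The \emph{weight} of a monomial is its total number of derivatives, a curvature factor counting as two. A monomial of weight $k$ in $\n w,\n^2w,\n^3w$ is bounded by $CE(w)^{k/6}$.

\section{Structure of the functional}\label{s:str}

For a function $u$ on a six-manifold we set
\[
p=\n u,\quad H=\n^2u,\quad h=\D u,\quad z=\n h,\quad N=|p|^2,\quad m=Np,
\]
\[
\xi=\tfrac15(hp-Hp),\qquad \eta=\tfrac15(hp+4Hp),\qquad\text{so that}\quad hp=4\xi+\eta,\quad Hp=\eta-\xi .
\]
We write $a\equiv b$ if $a-b$ is the divergence of a vector field depending polynomially on the first three derivatives of $u$. We write $a\gtrsim b$ if $a\ge b$ up to such a divergence.

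Expanding $\dv(hm)$ and $\dv(N^2p)$ we get
\begin{equation}\label{id1}
z\cdot m\equiv-8|\xi|^2-14\,\xi\cdot\eta-3|\eta|^2,\qquad \eta\cdot m\equiv0,\qquad \xi\cdot m\equiv\tfrac14hN^2 .
\end{equation}
Bochner's formula, multiplied by $h$ and by $N$, gives
\begin{equation}\label{id2}
\begin{aligned}
h|H|^2&\equiv-z\cdot(hp+Hp)-h\Ric(p,p),\\
N|H|^2&\equiv h^2N+2hp\cdot Hp-2|Hp|^2-N\Ric(p,p).
\end{aligned}
\end{equation}
The second identity can be rewritten as
\begin{equation}\label{id3}
20\,\xi\cdot\eta\equiv\big(N|H|^2-|Hp|^2-5|\xi|^2\big)+N\Ric(p,p).
\end{equation}
\emph{The bracket is nonnegative.} Indeed, in a frame whose first vector is parallel to $p$,
\[
|Hp|^2+5|\xi|^2=N\Big(H_{11}^2+\tfrac65\sum_{i>1}H_{1i}^2+\tfrac15\big(\sum_{i>1}H_{ii}\big)^2\Big)\le N|H|^2 .
\]

Define
\[
\La(u)=c_0|z|^2+z\cdot(c_1\xi+c_2\eta)+c_3|\xi|^2+c_4\,\xi\cdot\eta+c_5|\eta|^2+c_6hN^2+c_7N^3 .
\]
On the cylinder $\R\times\mathbb S^5$ let $\be=\partial_t$, let $\tau=|\n_\theta u|^2$ be the squared spherical gradient, and define $\La^c=\La+4\La_*$, where
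\[
\La_*(u)=d_1h^2+d_2|H\be|^2+d_3hN+d_4hu_t^2+d_5\tau^2+d_6\tau u_t^2+d_7u_t^4+d_8\tau+d_9u_t^2 .
\]
The coefficients are
\[
\begin{array}{c|cccccccc}
&c_0&c_1&c_2&c_3&c_4&c_5&c_6&c_7\\\hline
L&18&-136&56&592&416&192&48&32\\
D^2&360&-1600&560&5680&7760&2160&372&248
\end{array}
\]
\[
\begin{array}{c|ccccccccc}
&d_1&d_2&d_3&d_4&d_5&d_6&d_7&d_8&d_9\\\hline
L&6&36&12&48&-4&24&28&-48&0\\
D^2&204&1056&198&876&-94&396&490&-582&1890
\end{array}
\]

\begin{lem}\label{l:lag}
The expression $e^{6u}U_{e^{2u}g}$ is the Euler--Lagrange operator of $\La$ if $g$ is Euclidean, and of $\La^c$ if $g$ is the cylindrical metric.
\end{lem}

\begin{proof}
Both metrics have $Q=0$ and constant $J$. The Schouten tensor of $e^{2u}g$ is $\sP+B$, with $B=-H+p\otimes p-\frac N2g$. Its $g$-trace is $j=J-\varsigma$, with $\varsigma=h+2N$. We have $|\n j-2jp|^2\equiv|\n\varsigma|^2+2j^2\varsigma$. So by \eqref{Branson} a Lagrangian is
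\[
\g_1uP_6u+\g_2\big(|z+4Hp|^2+2Jj^2\big)+(\g_3-2\g_2)j^3-\g_4\,j|\sP+B|^2 .
\]
Now $|B|^2=|H|^2-2H(p,p)+hN+\frac32N^2$, and \eqref{id1}--\eqref{id2} give
\begin{align*}
\varsigma^3&\equiv-2z\cdot hp+6h^2N+12hN^2+8N^3,\\
\varsigma|B|^2&\equiv-z\cdot(hp+Hp)+3h^2N+2hp\cdot Hp-4|Hp|^2+\tfrac92hN^2+3N^3-\varsigma\Ric(p,p).
\end{align*}
In the Euclidean case $uP_6u$ may be replaced by $|z|^2$, and collecting terms we obtain $\La$.

On the cylinder we have $J=2$, $\sP=\frac12g-dt^2$ and $\Ric(p,p)=4\tau$. Separation of variables in $-|y|^6\D_{\R^6}^3$ gives $P_6=(4-\D)(\D^2-16\partial_t^2)$. Hence $uP_6u$ may be replaced by $|z|^2+4h^2+16|H\be|^2+64u_t^2$. Moreover
\[
|\sP+B|^2=|B|^2+2u_{tt}-2u_t^2-h-N+\tfrac32 .
\]
We use $|H|^2\equiv h^2-4\tau$, $hu_{tt}\equiv|H\be|^2$, $Nu_{tt}\equiv hu_t^2$ and $2H(p,p)\equiv-hN$. The terms of $-j|\sP+B|^2$ which are absent in the Euclidean case then reduce, up to a constant, to
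\[
-3h^2+2|H\be|^2-11hN+6hu_t^2-13N^2+4Nu_t^2+13N-4u_t^2 .
\]
The remaining new terms are $(6\g_3-8\g_2)\varsigma^2-(12\g_3-8\g_2)\varsigma$. Collecting everything gives $\La^c$.
\end{proof}

\begin{rem}
The normalization of \eqref{Branson} can be compared with Gilkey's formula for $a_6$ \cite{Gi}. Formula \eqref{Branson} gives $U=240\g_1$ on the unit sphere. Up to terms with an undifferentiated curvature factor, it gives
\[
U=2(\g_1+\g_2)\D^2J+(16\g_1+2\g_4)|\n\sP|^2+(4\g_2-6\g_3+4\g_4)|\n J|^2 .
\]
Gilkey's formula yields for these three coefficients $(36,144,-24)$ for $L$, and $(720,4224,-144)$ for $D^2$.
\end{rem}

On linear functions $\La^c(\nu t)=V(\nu)$, where
\[
V(\nu)=32\nu^6+112\nu^4\ \text{ for }L,\qquad V(\nu)=248\nu^6+1960\nu^4+7560\nu^2\ \text{ for }D^2 .
\]
In both cases $V'$ is an odd increasing bijection of $\R$, and $V'(1)=128\g_1$. For $u=s\log|y|$ on $\R^6$, at $|y|=1$, the fields $z,\xi,\eta$ are radial with components $-8s,s^2,0$. Hence
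\begin{equation}\label{Gamma}
\Gamma(s):=|y|^6\La(s\log|y|)=V(1+s)-V(1)-V'(1)s .
\end{equation}
Since $|\mathbb S^5|=\pi^3$, we note that $\pi^3\Gamma(-2)=-\pi^3\Gamma'(-2)=\kappa_0$.

We write
\[
D\La(w)[\varphi]=\frac d{ds}\Big|_{s=0}\La(w+s\varphi)=\sum_{k=1}^3\La_k(w)\cdot\n^k\varphi,\qquad |\La_k(w)|\le CE(w)^{1-k/6}.
\]
On a general manifold let $\cN^0$ be the Euler--Lagrange operator of $\int\La$. Both $\cN(w)$ and $\cN^0(w)$ are natural polynomials of weight six in the curvature and in the derivatives of $w$. By Lemma \ref{l:lag} they agree on flat metrics. So, once the covariant derivatives are symmetrized, each term of their difference contains a curvature factor, and at most four derivatives of $w$ in total. Therefore
\begin{equation}\label{split}
\cN(w)=\cN^0(w)+\cR(w),\qquad \cR(w)=\dv(T*\n^3w)+\cR'(w).
\end{equation}
Here $T$ is a smooth tensor and $\cR'$ is a polynomial of weight at most four in $\n w,\n^2w,\n^3w$, with smooth coefficients. In particular $|\cR'(w)|\le C(1+E(w)^{2/3})$.

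Note also that $\cN(w)$ equals $-2c_0\D^3w$ plus a polynomial in derivatives of lower order. Hence, for the equations below, local bounds on $\n w,\dots,\n^5w$ and on $e^w$ imply local bounds on all derivatives of $w$.

\begin{lem}\label{l:int}
For every smooth compactly supported $\chi\ge0$,
\[
\int\chi E(w)\le C\int\chi\big(|z|^2+|m|^2\big)+C\int|\n\chi|E(w)^{5/6}+C_g\int\chi ,
\]
with $C_g=0$ on $\R^6$.
\end{lem}

\begin{proof}
Commuting derivatives, $|\n^3w|^2\equiv|z|^2$ up to curvature terms bounded by $C_g(1+E^{2/3})$. Also $|H|^3=\dv(|H|Hp)+O(|p||H||\n^3w|)$. The vector fields under the divergences are $O(E^{5/6})$, and Young's inequality concludes the proof.
\end{proof}

The first inequality in the next lemma is a local form of the one Branson proved on the sphere \cite{Br}.

\begin{lem}\label{l:coer}
On $W^{3,2}(M)$ the functional $\int\La$ is weakly lower semicontinuous, and
\[
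\int\La(w)\ge\g_1\int|\n\D w|^2-C\int|\n w|^4,\qquad \int\La(w)\ge c\int E(w)-C .
\]
\end{lem}

\begin{proof}
Let $z'=z-4\xi$ and $m'=m+2\xi$. By \eqref{id1}, for $L$ and $D^2$ respectively,
\begin{align*}
\La&\equiv5|z|^2+\big[13|z'|^2-16z'\cdot m'+32|m'|^2+56z'\cdot\eta+144|\eta|^2\big]+416\,\xi\cdot\eta,\\
\La&\equiv191|z|^2+\big[169|z'|^2-124z'\cdot m'+248|m'|^2+560z'\cdot\eta+1788|\eta|^2\big]+8264\,\xi\cdot\eta .
\end{align*}
The brackets are positive definite in $(z',m',\eta)$. The two inequalities follow from \eqref{id3} and Lemma \ref{l:int}.

Along a weakly convergent sequence we may assume that $p$ and $H$ converge a.e. Then $z,\xi,\eta,m$ converge weakly in $L^2$, which takes care of the quadratic forms. To $\xi\cdot\eta$ we apply \eqref{id3} and Fatou's lemma.
\end{proof}

\begin{rem}\label{r:nonconvex}
For $L$ the functional $\int\La$ is not convex on $C_c^\infty(\R^6)$. On functions of one variable, $\La\equiv18(p'')^2-28(p')^3+192p^2(p')^2+32p^6$. The second variation of this expression at $p=-1/x$ in the direction $x^{3/2}$ is a negative multiple of $1/x$. It remains to truncate.
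\end{rem}

\section{Monotonicity and basic estimates}\label{s:mon}

In this section the vector fields implicit in $\equiv$ and $\gtrsim$ may also depend polynomially on $\be$ and on the parameter $\nu$.

\begin{pro}\label{p:mon}
Let $u$ be a smooth function on $\R\times\mathbb S^5$, let $\nu\in\R$ and let $\phi=u-\nu t$. Then
\[
\cM:=\tfrac14\big(D\La^c(u)-D\La^c(\nu t)\big)[\phi]\ \gtrsim\ \tau+\Pi,\qquad \Pi:=(u_t^3-\nu^3)(u_t-\nu).
\]
\end{pro}

\begin{proof}
Put $\e=\nu/4$. In this proof $p,N,m,\xi,\eta$ are the quantities associated with the function $u-\e t$, while $H,h,z,\tau$ are the same for $u$ and for $u-\e t$. Write $p=X\be+Y$ with $Y=\n_\theta u$, so that $\phi_t=X-3\e$. Since $\be$ is parallel,
\begin{equation}\label{id4}
\begin{gathered}
z\cdot\be\equiv\xi\cdot\be\equiv\eta\cdot\be\equiv0,\qquad z\cdot p\equiv-h^2,\qquad z\cdot X\be\equiv-|H\be|^2,\\
\xi\cdot N\be\equiv\eta\cdot N\be\equiv\tfrac15hNX,\\
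\xi\cdot\mathbf v\equiv\tfrac3{10}h\,p\cdot\mathbf v,\qquad \eta\cdot\mathbf v\equiv-\tfrac15h\,p\cdot\mathbf v\qquad\text{for }\mathbf v\in\{p,\ Xp,\ X\be\}.
\end{gathered}
\end{equation}
The second line follows from $Hp\cdot N\be=\frac14\partial_tN^2$. The third follows by expanding $\dv(Np)$, $\dv(NXp)$ and $\dv(X^2p)$. Moreover \eqref{id3} gives
\begin{equation}\label{id5}
5\,\xi\cdot\eta\gtrsim N\tau .
\end{equation}

\smallskip
\noindent{\bf Step 1: computation of $\cM$.}
We differentiate $\La^c(\nu t+s\phi)$ at $s=1$ and $s=0$. The cubic terms change by a divergence when a multiple of $\be$ is added to the gradient, so they are just multiplied by three.

The quartic part of $\La$ is a quadratic form $\mathcal Q$ in the gradient, with coefficients quadratic in $H$. It contributes
\[
2\mathcal Q(\n u,\n u+\n\phi)=4\mathcal Q(p+\e\be,p-\e\be)=4\mathcal Q(p,p)-4\e^2\mathcal Q(\be,\be).
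\]
Here $\mathcal Q(\be,\be)\equiv c_8h^2+c_9|H\be|^2$, with $(c_8,c_9)=(48,144)$ for $L$ and $(624,1536)$ for $D^2$.

The quintic part contributes $c_6h(N+2\e X+\e^2)(5N-6\e X-11\e^2)$. Thus $\cM\equiv\cM_1+\cM_2$, where
\begin{align*}
\cM_1={}&\tfrac12c_0|z|^2+\tfrac34z\cdot(c_1\xi+c_2\eta)+c_3|\xi|^2+c_4\,\xi\cdot\eta+c_5|\eta|^2-\e^2(c_8h^2+c_9|H\be|^2)\\
&+\tfrac14c_6h\big(5N^2+4\e NX-6\e^2N-12\e^2X^2\big)+\tfrac32c_7W,\\
\cM_2={}&2d_1h^2+2d_2|H\be|^2+3d_3hN+3d_4hX^2+4d_5\tau^2+4d_6(X^2-\e^2)\tau\\
&+4d_7\Pi+2d_8\tau+2d_9\phi_t^2,
\end{align*}
and $W=(|\n u|^4\n u-\nu^5\be)\cdot\n\phi$.

\smallskip
\noindent{\bf Step 2: $\cM_1$ for the conformal Laplacian.}
Let $\omega=3z-17\xi+7\eta$. The first five terms of $\cM_1$ equal $|\omega|^2+303|\xi|^2+654\,\xi\cdot\eta+143|\eta|^2$. Introduce
\[
\bG=3m-8\e^2p-24\e^2X\be+15\e^3\be,\qquad \bF=m+\tfrac12\e Xp+\tfrac32\e N\be+3\e^2X\be-54\e^3\be .
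\]
Both fields vanish where $\n\phi=0$. By \eqref{id1} and \eqref{id4},
\begin{align*}
2\omega\cdot\bG\equiv{}&-144|\xi|^2-252\,\xi\cdot\eta-54|\eta|^2+\e^2(48h^2+144|H\be|^2)\\
&+h\big(-\tfrac{51}2N^2+104\e^2N+312\e^2X^2\big).
\end{align*}
Therefore
\begin{align*}
\cM_1\equiv{}&|\omega-\bG|^2+159|\xi|^2+402\,\xi\cdot\eta+89|\eta|^2\\
&+h\big(\tfrac{69}2N^2+48\e NX+32\e^2N+168\e^2X^2\big)+48W-|\bG|^2 .
\end{align*}
Next let $\omega'=\frac1{40}(92\xi-47\eta)$. Then
\begin{align*}
30|\omega'|^2&=158.7|\xi|^2-162.15\,\xi\cdot\eta+41.41875|\eta|^2,\\
60\,\omega'\cdot\bF&\equiv h\big(\tfrac{69}2N^2+48\e NX+\tfrac{333}2\e^2X^2\big).
\end{align*}
After completing the square $30|\omega'+\bF|^2$, the terms linear in $h$ that remain are
\[
\e^2h\big(32N+\tfrac32X^2\big)\equiv-5\e^2\eta\cdot\big(32\n\phi+\tfrac32\phi_t\be\big)\ge-47|\eta|^2-150\e^4|\n\phi|^2 .
\]
The coefficient of $\xi\cdot\eta$ is now $564.15$. By \eqref{id5} we get
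\begin{equation}\label{ML}
\cM_1\gtrsim|\omega-\bG|^2+\tfrac3{10}|\xi|^2+\tfrac12|\eta|^2+112N\tau+Z_L ,
\end{equation}
where
\[
Z_L=48W-30|\bF|^2-|\bG|^2-150\e^4|\n\phi|^2 .
\]
This is a polynomial in $\e,X,\tau$, and it is nonnegative by Lemma \ref{l:poly}. Finally, by \eqref{id4},
\begin{equation}\label{ML2}
\begin{aligned}
|\omega-\bG|^2&\ge-4(\omega-\bG)\cdot Y-4\tau\\
&\equiv12(h^2-|H\be|^2)+26h\tau+(12N-32\e^2-4)\tau .
\end{aligned}
\end{equation}

\smallskip
\noindent{\bf Step 3: $\cM_1$ for the Dirac operator.}
Now let $\omega=6z-20\xi+7\eta$. The first five terms of $\cM_1$ equal $5|\omega|^2+3680|\xi|^2+9160\,\xi\cdot\eta+1915|\eta|^2$. Take
\[
\bG=-\e^2(11\n\phi+25\phi_t\be),\qquad \bF=m+\e N\be-36\e^3\be .
\]
By \eqref{id1} and \eqref{id4},
\begin{align*}
10\,\omega\cdot\bG&\equiv\e^2\big(660h^2+1500|H\be|^2+814hN+1850hX^2\big),\\
1860\,\xi\cdot\bF&\equiv h(465N^2+372\e NX).
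\end{align*}
So the terms of $\cM_1$ from the sixth on, added to $10\,\omega\cdot\bG$, are $\equiv$ to
\[
36\e^2(h^2-|H\be|^2)+1860\,\xi\cdot\bF-5\e^2\eta\cdot(256\n\phi+734\phi_t\be)+372W .
\]
We have $h^2\gtrsim|H\be|^2$, by \eqref{id6} below. The second term is at least $-3600|\xi|^2-248|\bF|^2$. The third is at least $-1910|\eta|^2-\e^4(215\tau+3210\phi_t^2)$. Also $5|\bG|^2=\e^4(605\tau+6480\phi_t^2)$. With \eqref{id5} this gives
\begin{equation}\label{MD}
\cM_1\gtrsim5|\omega-\bG|^2+80|\xi|^2+5|\eta|^2+1832N\tau+124Z_D,
\end{equation}
where
\[
Z_D=3W-2|\bF|^2-\e^4(7\tau+80\phi_t^2).
\]
Again $Z_D\ge0$ by Lemma \ref{l:poly}.

\smallskip
\noindent{\bf Step 4: the terms of lower order.}
Let $b=\n_\theta u_t$ and $h_\theta=\D_\theta u$. Then $|H\be|^2=u_{tt}^2+|b|^2$, and
\begin{equation}\label{id6}
h^2\equiv u_{tt}^2+2|b|^2+h_\theta^2,\qquad hX^2\equiv u_{tt}\tau\equiv-2X\,b\cdot Y .
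\end{equation}
We add $\cM_2$ to \eqref{ML}--\eqref{ML2}, respectively to \eqref{MD}, and discard nonnegative terms. The result is
\[
\cM\gtrsim b_1h_\theta^2+b_2h_\theta\tau+b_3u_{tt}^2+b_4|b|^2+b_5u_{tt}\tau+b_6\tau^2+b_7X^2\tau-b_8\e^2\tau+b_9\Pi-b_{10}\tau ,
\]
with
\[
\begin{array}{c|cccccccccc}
&b_1&b_2&b_3&b_4&b_5&b_6&b_7&b_8&b_9&b_{10}\\\hline
L&24&62&84&108&242&108&220&128&112&100\\
D^2&408&594&2520&2928&3816&1456&3416&1584&1960&1164
\end{array}
\]
Let $S$ be the trace-free Hessian of $u$ on $\mathbb S^5$. Bochner's formula gives $h_\theta^2\equiv\frac54|S|^2+5\tau$. Expanding $\dv(\tau Y)$ gives $h_\theta\tau\equiv-\frac{10}7S(Y,Y)$. Since $S(Y,Y)^2\le\frac45|S|^2\tau^2$, we obtain
\[
b_1h_\theta^2+b_2h_\theta\tau\gtrsim5b_1\tau-\frac{16b_2^2}{49b_1}\tau^2 .
\]
Writing $u_{tt}\tau\equiv\frac12u_{tt}\tau-X\,b\cdot Y$, we also have
\[
b_3u_{tt}^2+b_4|b|^2+b_5u_{tt}\tau\gtrsim-\frac{b_5^2}{16b_3}\tau^2-\frac{b_5^2}{4b_4}X^2\tau .
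\]
Finally $X^2\ge9\e^2+6\e\phi_t$ and $\Pi\ge\frac34\nu^2\phi_t^2=12\e^2\phi_t^2$, whence
\[
\e^2\tau\le\tfrac19X^2\tau+\tfrac23|\e\phi_t|\tau\le\tfrac19X^2\tau+\tfrac1{36}\tau^2+\tfrac13\Pi .
\]
Inserting these three inequalities, we find
\[
\cM\gtrsim8\tau^2+70X^2\tau+69\Pi+20\tau\quad\text{for }L,
\]
\[
\cM\gtrsim768\tau^2+1996X^2\tau+1432\Pi+876\tau\quad\text{for }D^2 .\qedhere
\]
\end{proof}

The case $\nu=0$ of this computation applies on any manifold.

\begin{cor}\label{c:gar}
For every smooth compactly supported $\chi\ge0$,
\[
\int\chi\,D\La(w)[w]\ge c\int\chi E(w)-C\int|\n\chi|E(w)^{5/6}-C_g\int\chi,
\]
with $C_g=0$ on $\R^6$.
\end{cor}

\begin{proof}
For $\e=0$ we have $4\cM_1=D\La(w)[w]$, $Z_L=9|m|^2$ and $Z_D=|m|^2$. In this case \eqref{ML} and \eqref{MD} use only \eqref{id1} and \eqref{id3}. They therefore hold on any six-manifold, with the multiple of $N\tau$ replaced by $-C_gN^2$. So $D\La(w)[w]\gtrsim c(|z|^2+|m|^2)-C_gN^2$, the implicit vector field being $O(E^{5/6})$. Now apply Lemma \ref{l:int}.
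\end{proof}

As in \cite[Theorem 2.1]{EM}, we next test the equation with bounded functions of the solution. The point here is that the estimate is uniform in the level, and so is invariant under scaling.

\begin{pro}\label{p:level}
If $w$ is smooth on $M$ and $\|\cN(w)\|_{L^1}\le C_0$, then
\[
\sup_{a\in\R}\int_{\{|w-a|<1\}}E(w)\le C(M,g,C_0).
\]
\end{pro}

\begin{proof}
Assume $\ov w=0$, and let $I=1+\int E(w)^{2/3}$. For small $\theta>0$ put $\varphi=\psi(w-a)$, where $\psi(0)=0$ and $\psi'(s)=1/\cosh(\theta s)$. Let $\chi=\psi'(w-a)$. Then $|\varphi|\le C/\theta$ and $|\n\chi|\le\theta\chi E^{1/6}$. Moreover $\n^k\varphi=\chi\n^kw+O(\theta\chi E^{k/6})$ for $k\le3$. By Corollary \ref{c:gar},
\[
\int\cN^0(w)\varphi=\int D\La(w)[\varphi]\ge(c-C\theta)\int\chi E-C .
\]
Fix $\theta$ with $C\theta<c$. By \eqref{split} the left-hand side is at most $CI$. Hence $\int_{\{|w-a|<1\}}E\le CI$ for all $a$.

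Summing over integers $a$, we get $\int E(1+|w|)^{-3/2}\le CI$. The inequalities of H\"older and Poincar\'e now give
\[
\int E^{2/3}\le CI^{2/3}\,\big\|1+|w|\big\|_{L^3}\le CI^{2/3}\big(1+\|\n w\|_{L^4}\big)\le CI^{11/12}.
\]
So $I\le C$.
\end{proof}

\section{Fundamental solutions}\label{s:fund}

In this section the metric is Euclidean, so $\cN=\cN^0$. We begin with a Liouville theorem.

\begin{pro}\label{p:liou}
Let $v$ be a smooth solution of $\cN(v)=0$ in $\R^6$. Suppose that $\n v$ is bounded and that $\sup_a\int_{\{|v-a|<1\}}E(v)<\infty$. Then $v$ is constant.
\end{pro}

\begin{proof}
For $R\ge2$ let $I(R)=\int_{B_R}E(v)$. By assumption $I(R)\le C(1+\operatorname{osc}_{B_R}v)$. We estimate the oscillation by a Riesz potential, split at distance one:
\[
\operatorname{osc}_{B_R}v\le C\sup_{x\in B_R}\int_{B_R}\frac{|\n v(y)|}{|x-y|^5}\,dy\le C+CI(R)^{1/6}(\log R)^{5/6}.
\]
Hence $I(R)\le C\log R$. In particular $a(R)=I(2R)-I(R)$ is bounded along some sequence $R\to\infty$.

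Test the equation with $\chi(v-c)$, where $\chi$ is a standard cut-off between $B_R$ and $B_{2R}$, and $c$ is the mean of $v$ on the annulus. By the inequalities of H\"older and Poincar\'e, each term containing a derivative of $\chi$ is at most $C(a(R)+a(R)^{2/3})$. Corollary \ref{c:gar} gives
\[
I(R)\le C\big(a(R)+a(R)^{2/3}\big).
\]
Thus $I$ is bounded. Then $a(R)\to0$, and the same inequality gives $I\equiv0$.
\end{proof}

We now consider smooth functions on $\R^6\setminus\{0\}$ such that
\begin{equation}\label{sing}
|y|^k|\n^kv(y)|\le C,\qquad k=1,\dots,5 .
\end{equation}

\begin{thm}\label{t:cone}
If $v$ satisfies \eqref{sing} and $\cN(v)=0$ in $\R^6\setminus\{0\}$, then $v=s\log|y|+c$ for some constants $s,c$.
\end{thm}

\begin{proof}
By Lemma \ref{l:lag}, $u(t,\theta)=v(e^t\theta)+t$ solves the Euler--Lagrange equation of $\La^c$, as does every function $\nu t$. The derivatives of $u$ of orders one to five are bounded.

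Fix a smooth function $\psi(t)$ equal to $0$ near $-\infty$ and to $1$ near $+\infty$. We have $\int D\La^c(\nu t)[\psi]=\pi^3V'(\nu)$, so we can choose $\nu$ for which this equals $\int D\La^c(u)[\psi]$. Then
\begin{equation}\label{test}
\int\big(D\La^c(u)-D\La^c(\nu t)\big)[\varphi]=0
\end{equation}
for every $\varphi$ which is constant near each of the two ends. Indeed, such a $\varphi$ is a linear combination of $1$, $\psi$ and a compactly supported function.

Let $\phi=u-\nu t$ and
\[
\beta(T)=\sup_{T\le|t|\le T+1}\big(|\n\phi|+|\n^2\phi|+|\n^3\phi|\big).
\]
Choose $\varphi$ equal to $\phi$ for $|t|\le T$ and constant on each component of $\{|t|\ge T+1\}$, with first three derivatives $O(\beta(T))$ in between. Then \eqref{test} gives $\int_{\{|t|<T\}}\cM=O(\beta(T))$.

The vector field implicit in Proposition \ref{p:mon} is a constant multiple of $\be$ plus a polynomial in the derivatives of $\phi$ with no constant term. Since $\Pi\ge\frac14\phi_t^4$, it follows that
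\[
\int_{\{|t|<T\}}\big(|\n_\theta\phi|^2+\phi_t^4\big)\le C\beta(T).
\]
As $\beta$ is bounded, the integral over the whole cylinder is finite. By uniform continuity $\n\phi\to0$ as $|t|\to\infty$, and by interpolation $\beta(T)\to0$. Hence $\n\phi\equiv0$.
\end{proof}

Fix a radial function $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Define the \emph{flux}
\[
\Phi_R(v)=\int D\La(v)[\chi(\cdot/R)].
\]
It depends only on the derivatives of $v$ in $B_{2R}\setminus B_R$, and it is invariant under scaling. On radial functions $|y|^6\La$ is a polynomial with constant coefficients in the derivatives with respect to $\log|y|$. Therefore
\begin{equation}\label{flux}
\Phi_R(s\log|y|)=-\pi^3\Gamma'(s).
\end{equation}
This is a decreasing bijection in $s$, which takes the value $\kappa_0$ at $s=-2$.

\begin{lem}\label{l:asy}
Let $v$ satisfy \eqref{sing} and $\cN(v)=\mu e^{6v}$ in $\R^6\setminus\{0\}$, with $\mu\in\R$ and $\int e^{6v}<\infty$. As $R\to0$, the functions $v(R\,\cdot)$ converge, up to additive constants, in $C^\infty_{loc}(\R^6\setminus\{0\})$ to $s_0\log|y|$. Here $-\pi^3\Gamma'(s_0)=\lim_{R\to0}\Phi_R(v)$ and $s_0\ge-1$. The same holds as $R\to\infty$, with a slope $s_\infty\le-1$.
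\end{lem}

\begin{proof}
The fluxes have limits because $e^{6v}$ is integrable. The functions $R^6e^{6v(Ry)}$ tend to zero in $L^1_{loc}(\R^6\setminus\{0\})$, and so locally uniformly by \eqref{sing}. Hence every sequence of rescalings has a subsequence converging, up to constants, to a function as in Theorem \ref{t:cone}. Its slope is determined by \eqref{flux}.

In particular $y\cdot\n v$ tends uniformly to $s_0$ at the origin and to $s_\infty$ at infinity. The inequalities follow from $\int e^{6v}<\infty$.
\end{proof}

As in \cite{EM}, a Pohozaev identity now singles out one value of the slope.

\begin{pro}\label{p:mass}
Let $v\in C^\infty(\R^6)$ satisfy \eqref{sing} and $\cN(v)=\mu e^{6v}$, with $\mu\in\R$ and $\int e^{6v}<\infty$. Then $\mu\int e^{6v}=\kappa_0$.
\end{pro}

\begin{proof}
Let $v_R=v(R\,\cdot)+\log R$, which solves the same equation, and let $\psi=1+y\cdot\n v_R$. Then
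\[
\int\cN(v_R)\psi\chi=-\frac\mu6\int e^{6v_R}\,y\cdot\n\chi\to0\qquad\text{as }R\to\infty .
\]
By homogeneity $D\La(v_R)[\psi]=\dv(y\La(v_R))$. So the left-hand side equals
\[
\int\Big(D\La(v_R)[\chi\psi]-\chi D\La(v_R)[\psi]-\La(v_R)\,y\cdot\n\chi\Big).
\]
This integrand is supported in $\ov{B_2}\setminus B_1$, and we may pass to the limit by Lemma \ref{l:asy}. With $s=s_\infty$ we obtain $(1+s)\Gamma'(s)=\Gamma(s)$.

By \eqref{Gamma} this says that the function $\nu V'(\nu)-V(\nu)$ takes the same value at $\nu=1+s$ and at $\nu=1$. That function is even and strictly increasing in $|\nu|$. Since $s\le-1$, we get $s=-2$. Finally $\mu\int e^{6v}=\lim_{R\to\infty}\Phi_R(v)=-\pi^3\Gamma'(-2)=\kappa_0$.
\end{proof}

\section{Blow-up analysis}\label{s:blow}

Let $w_n$ be as in Theorem \ref{t:quant} and let $\kappa_\infty=\lim\kappa_n$. We pass to subsequences without further mention. Set
\[
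\Theta_n=e^{w_n}+\sum_{k=1}^5|\n^kw_n|^{1/k}.
\]
If $\Theta_n$ is uniformly bounded, then so is $w_n$, because the volume is one. Alternative i) then holds by elliptic regularity. So we assume that $\max_M\Theta_n\to\infty$.

The first lemma shows that the derivatives can become large only where volume concentrates.

\begin{lem}\label{l:vol}
There is $K_0>1$ with the following property. If $r=1/\Theta_n(x)\le1/K_0$ and $\Theta_n\le2/r$ on $B_{K_0r}(x)$, then $re^{w_n(x)}\ge1/K_0$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $K_0\to\infty$. The functions $w_n(\exp_x(ry))-w_n(x)$ then converge in $C^\infty_{loc}(\R^6)$ to a solution $v$ of $\cN(v)=0$. It has bounded gradient and satisfies $\sum_{k=1}^5|\n^kv(0)|^{1/k}=1$.

The norms $\|\cN(w_n)\|_{L^1}$ are bounded. By Proposition \ref{p:level}, scale invariance and Fatou's lemma, $v$ satisfies the assumptions of Proposition \ref{p:liou}. So $v$ is constant, a contradiction.
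\end{proof}

We now select the bubbles as in \cite{DR,LS}.

\begin{lem}\label{l:sel}
There are $l\ge1$ sequences of points $x_n^j$, with scales $r_n^j=1/\Theta_n(x_n^j)\to0$, such that $d(x_n^i,x_n^j)/r_n^j\to\infty$ for $i\ne j$ and
\begin{equation}\label{dist}
d_n\Theta_n\le C\quad\text{on }M,\qquad\text{where }d_n=\min_jd(\cdot,x_n^j).
\end{equation}
Moreover, for each $j$,
\begin{equation}\label{each}
\lim_{R\to\infty}\lim_{n\to\infty}\kappa_n\int_{B_{Rr_n^j}(x_n^j)}e^{6w_n}=\kappa_0 .
\end{equation}
In particular $\kappa_\infty>0$.
\end{lem}

\begin{proof}
Start with $d_n\equiv1$. As long as $\max d_n\Theta_n\to\infty$, we add a maximum point $x_n$ of $d_n\Theta_n$ to the list, and update $d_n$.

Let $r_n=1/\Theta_n(x_n)$. By maximality $\Theta_n\le2/r_n$ on the ball of radius $d_n(x_n)/2$ about $x_n$, and $d_n(x_n)/r_n\to\infty$. The same bound at an earlier point $x_n^j$ shows that $d(x_n,x_n^j)/r_n^j\to\infty$, since otherwise $d_n(x_n)\Theta_n(x_n)$ would be bounded. So the balls $B_{r_n^j}(x_n^j)$ are disjoint for large $n$. By Lemma \ref{l:vol} and the gradient bound, each of them carries a volume bounded below by a fixed positive constant. Hence the procedure stops, and \eqref{dist} holds.

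The functions $w_n(\exp_{x_n^j}(r_n^jy))+\log r_n^j$ converge in $C^\infty_{loc}(\R^6)$ to a solution of $\cN(v)=\kappa_\infty e^{6v}$ with $\int e^{6v}\le1$. This solution satisfies \eqref{sing} because of \eqref{dist}. Proposition \ref{p:mass} gives \eqref{each}.
\end{proof}

It remains to show that no volume is left outside the bubbles.

\begin{lem}\label{l:neck}
There is $K>1$ such that the following holds for all large $n$ and all $j$. Let $\rho=d(x,x_n^j)\in[Kr_n^j,1/K]$, and suppose that $\rho/d(x_n^i,x_n^j)\notin[1/K,K]$ for every $i\ne j$. Then $\rho\,\partial_\rho w_n(x)\le-\frac32$.
\end{lem}

\begin{proof}
Suppose that this fails at points $x_n$, with radii $\rho_n$, for a sequence $K_n\to\infty$. Rescale by $\rho_n$ about $x_n^j$. All the points $x_n^i$ then tend to $0$ or to $\infty$. By \eqref{dist}, the functions $w_n(\exp_{x_n^j}(\rho_ny))-w_n(x_n)$ converge in $C^\infty_{loc}(\R^6\setminus\{0\})$ to a function $v$ satisfying \eqref{sing} and
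\[
\cN(v)=\mu e^{6v},\qquad \mu=\lim_n\kappa_n\rho_n^6e^{6w_n(x_n)}\ge0 .
\]
If $\mu>0$, then $\int e^{6v}<\infty$ by Fatou's lemma.

Fix $R>0$ and test the equation for $w_n$ with $\chi_n=\chi(\exp_{x_n^j}^{-1}(\cdot)/(R\rho_n))$. By \eqref{split} and \eqref{dist} we have $|\cR(w_n)|\le Cd_n^{-4}$, so $\int\cR(w_n)\chi_n=O(\rho_n^2)$. Since $\rho_n/r_n^j\to\infty$, \eqref{each} gives
\[
\Phi_R(v)=\lim_n\kappa_n\int e^{6w_n}\chi_n\ge\kappa_0 .
\]
If $\mu>0$, Lemma \ref{l:asy} and \eqref{flux} give both $s_0\le-2$ and $s_0\ge-1$, which is impossible. So $\mu=0$. By Theorem \ref{t:cone} and \eqref{flux}, $v=s\log|y|+c$ with $s\le-2$. This contradicts the choice of $x_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quant}]
Let $x\in M$, and let $x_n^j$ be a nearest selected point. Suppose that $\rho=d(x,x_n^j)\ge r_n^j$. Along a minimizing geodesic from $x_n^j$ to $x$, the function $d_n$ is the distance from $x_n^j$. So $|\rho\,\partial_\rho w_n|\le C$ there, by \eqref{dist}.

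The radii in $[r_n^j,\operatorname{diam}M]$ not covered by Lemma \ref{l:neck} form a set of bounded measure with respect to $d\rho/\rho$. Integrating along the geodesic, we get
\[
e^{w_n(x)}\le\frac C{r_n^j}\Big(\frac{r_n^j}{\rho}\Big)^{3/2}.
\]
Hence the integral of $e^{6w_n}$ outside $\bigcup_jB_{Rr_n^j}(x_n^j)$ is at most $CR^{-3}$. Together with \eqref{each} and Lemma \ref{l:vol}, this gives ii) with $x^j=\lim_nx_n^j$.
\end{proof}

\section{Moser--Trudinger inequalities and existence results}\label{s:ex}

Let $\mathcal H=\{w\in W^{3,2}(M):\ov w=0\}$. On $\mathcal H$ we define
\[
\mathcal E(w)=\int\La(w)+\mathcal E_1(w),\qquad \mathcal E_1(w)=\int U_gw+\int_0^1\!\!\int w\,\cR(sw)\,ds,
\]
the divergence in \eqref{split} being integrated by parts. By H\"older's inequality and Rellich's theorem, $\mathcal E_1$ is weakly continuous and
\begin{equation}\label{E1}
|\mathcal E_1(w)|\le C\Big(1+\int E(w)\Big)^{5/6}.
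\end{equation}
So, by Lemma \ref{l:coer}, $\mathcal E$ is coercive and weakly lower semicontinuous. For $\mu\in\R$ let
\[
F_\mu(w)=\mathcal E(w)-\frac\mu6\log\fint e^{6w}.
\]

Integrating \eqref{var} along the path $e^{2sw}g$, we see that $\mathcal E(w)$ is a fixed nonzero multiple of $\log(\det A_{e^{2w}g}/\det A_g)$, and that its gradient is $\cN(w)+U_g$. Similarly, if $\tilde g$ is the multiple of $e^{2w}g$ with the same volume as $g$, then
\begin{equation}\label{polya}
\log\frac{\det A_{\tilde g}}{\det A_g}=\mp\frac{2}{3\cdot7!\,(4\pi)^3}\,F_\kappa(w).
\end{equation}
The critical points of $F_\mu$ are the weak solutions of
\begin{equation}\label{ELmu}
\cN(w)+U_g+\frac{\mu-\kappa}{\operatorname{Vol}(M)}=\mu\frac{e^{6w}}{\int e^{6w}} .
\end{equation}
They are smooth by Proposition \ref{p:reg}.

\subsection{Sharp and improved inequalities}

We use Adams' inequality on closed manifolds, due to Fontana \cite{Fo}. It states that $\int\exp\big(384\pi^3(v-\ov v)^2/\|\n\D v\|_{L^2}^2\big)\le C$ for nonconstant $v\in W^{3,2}(M)$. Since $\kappa_0=256\pi^3\g_1$, it implies
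\begin{equation}\label{adams}
\frac{\kappa_0}6\log\int e^{6(v-\ov v)}\le\g_1\int|\n\D v|^2+C .
\end{equation}
The next statement is the improvement of Chen and Li \cite{CL}, in the form needed here.

\begin{pro}\label{p:MT}
Let $k\ge0$ and $\e>0$, and let $\Omega_0,\dots,\Omega_k\subset M$ be open sets with disjoint closures. If $w\in\mathcal H$ satisfies $\int_{\Omega_i}e^{6w}\ge\e\int e^{6w}$ for all $i$, then
\[
(k+1)\frac{\kappa_0}6\log\int e^{6w}\le(1+\e)\,\mathcal E(w)+C,
\]
with $C$ independent of $w$.
\end{pro}

\begin{proof}
Choose cut-offs $0\le\chi_i\le1$ with disjoint supports and with $\chi_i=1$ on $\Omega_i$. We apply \eqref{adams} to each $\chi_iw$ and sum. The left-hand side above is then at most $\g_1\int|\n\D w|^2+C(1+\int E(w))^{5/6}$. The conclusion follows from Lemma \ref{l:coer} and \eqref{E1}.
\end{proof}

\subsection{The topological argument}

For $k\ge1$ let $M_k$ be the set of probability measures on $M$ supported in at most $k$ points, with the weak topology. We use two standard facts; see \cite{DM,Nd}, and \cite{BC,BJMR}. First, $M_k$ is compact and not contractible. Second, it is a retract of a neighbourhood $\mathcal O$ in the space of all probability measures.

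Let $\varrho^2$ be a smooth function on $M\times M$ which equals $d^2$ near the diagonal and is positive off the diagonal. For $\sigma=\sum_{i=1}^kt_i\delta_{x_i}\in M_k$ and large $\lambda$, put
\[
\varphi_{\lambda,\sigma}=\frac16\log\sum_it_i\big(\lambda^{-1}+\lambda\varrho^2(\cdot,x_i)\big)^{-6}.
\]
As $\lambda\to\infty$, the measures $e^{6\varphi_{\lambda,\sigma}}dv$ converge to a fixed positive multiple of $\sigma$, uniformly in $\sigma$.

\begin{lem}\label{l:test}
As $\lambda\to\infty$, uniformly in $\sigma\in M_k$ and for bounded $\mu$,
\[
F_\mu(\varphi_{\lambda,\sigma}-\ov\varphi_{\lambda,\sigma})\le(k\kappa_0-\mu+o(1))\log\lambda .
\]
\end{lem}

\begin{proof}
Write $\varphi=\varphi_{\lambda,\sigma}$, and let $\rho$ be the distance from $\{x_1,\dots,x_k\}$. Then
\[
|\n^a\varphi|\le C_a(\lambda^{-1}+\rho)^{-a}\quad(a\ge1),\qquad |\varphi+\log\lambda|\le C(1+|\log\rho|).
\]
Hence $\ov\varphi=-\log\lambda+O(1)$ and $\mathcal E_1(\varphi-\ov\varphi)=O(1)$. Also $\frac16\log\fint e^{6(\varphi-\ov\varphi)}=\log\lambda+O(1)$. It remains to estimate $\int\La(\varphi)$.

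Fix a large $K$, and consider the set where $x_j$ is the nearest point. Remove from $[K/\lambda,1/K]$ the radii $\rho$ which are within a factor $K$ of some distance $d(x_i,x_j)$. At most $k$ intervals remain. On each of them
\[
\lambda^6e^{6\varphi}=(a\rho^{-12}+b)\big(1+O(K^{-1})\big)
\]
in the scale-invariant $C^3$ norm. The constants $a,b\ge0$, not both zero, collect the contributions of the near points and of the far points.

Remove also the radii for which $a\rho^{-12}$ and $b$ are within a factor $K$ of each other. On what is left, the first three derivatives of $\varphi$ are within $O(K^{-1})$, in the scale-invariant norm, of those of $-2\log\rho$ or of a constant. So there $\rho^6\La(\varphi)\le\Gamma(-2)+O(K^{-1})$.

The removed radii, together with the regions $\rho\le K/\lambda$ and $\rho\ge1/K$, contribute $O(\log K)$. Since $\pi^3\Gamma(-2)=\kappa_0$, we obtain
\[
\int\La(\varphi)\le k(\kappa_0+CK^{-1})\log\lambda+C\log K .
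\]
As $K$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}]
The compactness statement is contained in Theorem \ref{t:quant}.

Suppose that $\kappa<\kappa_0$. By Jensen's inequality $\log\fint e^{6w}\ge0$ on $\mathcal H$. With Proposition \ref{p:MT} for $k=0$ and $\Omega_0=M$, this shows that $F_\kappa$ is coercive. It is weakly lower semicontinuous, because $w\mapsto e^{6w}$ is compact from $\mathcal H$ to $L^1$. So it has a minimizer. This is smooth, and by \eqref{polya} it gives the required extremum.

Now let $k\kappa_0<\kappa<(k+1)\kappa_0$ with $k\ge1$. Fix a compact interval $I\subset(k\kappa_0,(k+1)\kappa_0)$ with $\kappa$ in its interior.

We claim that there is $\Xi>0$ such that, for $\mu\in I$,
\[
F_\mu(w)\le-\Xi\quad\Longrightarrow\quad e^{6w}dv\Big/\!\int e^{6w}\in\mathcal O .
\]
Otherwise there is a sequence with $F_{\max I}(w_n)\to-\infty$ whose normalized volumes converge to a measure outside $M_k$. That measure charges $k+1$ open sets with disjoint closures, and Proposition \ref{p:MT} gives a contradiction. Composing with the retraction, we obtain a continuous map $\Psi$ from these sublevels to $M_k$.

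By Lemma \ref{l:test} we can fix $\lambda$ so large that the map $\varpi_0(\sigma)=\varphi_{\lambda,\sigma}-\ov\varphi_{\lambda,\sigma}$ satisfies $F_\mu\circ\varpi_0\le-2\Xi$ for all $\mu\in I$. We may also assume that the segment from $\sigma$ to the normalized volume of $\varpi_0(\sigma)$ lies in $\mathcal O$ for every $\sigma$. Then $\Psi\circ\varpi_0$ is homotopic to the identity of $M_k$. Define
\[
c(\mu)=\inf_\varpi\ \max\,F_\mu\circ\varpi ,
\]
where $\varpi$ ranges over the continuous extensions of $\varpi_0$ to the cone over $M_k$, with values in $\mathcal H$. Since $M_k$ is not contractible, $c(\mu)\ge-\Xi$.

The function $c$ is nonincreasing, and we apply Struwe's monotonicity argument \cite{St}. Let $\mu$ be an interior point of $I$ at which $c$ is differentiable, and let $\mu_n\uparrow\mu$. Choose $\varpi_n$ with $\max F_{\mu_n}\circ\varpi_n\le c(\mu_n)+\mu-\mu_n$. Then $\max F_\mu\circ\varpi_n\to c(\mu)$. At the points of the image of $\varpi_n$ where $F_\mu\ge c(\mu)-(\mu-\mu_n)$, we have for large $n$
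\[
\tfrac16\log\fint e^{6w}\le|c'(\mu)|+3 .
\]
By the coercivity of $\mathcal E$, these points lie in a fixed ball of $\mathcal H$. The deformation lemma then yields a bounded Palais--Smale sequence for $F_\mu$.

Its weak limit solves \eqref{ELmu}. Indeed $\La_1,\La_2,\La_3$ and $\cR'$ are affine in $\n^3w$, while $\n^2w$ and $\n w$ converge strongly in $L^q$ for $q<3$ and $q<6$ respectively.

We thus have smooth solutions of \eqref{ELmu} for a sequence $\mu\to\kappa$. After normalizing the volume, Theorem \ref{t:quant} shows that a subsequence converges to a solution of \eqref{EL}.
\end{proof}

\section{Appendix}

We first prove the two inequalities used in Proposition \ref{p:mon}.

\begin{lem}\label{l:poly}
The polynomials $Z_L$ and $Z_D$ are nonnegative for $\e,X\in\R$ and $\tau\ge0$.
\end{lem}

\begin{proof}
By homogeneity and continuity we may take $\e=1$. Write $\sigma=\phi_t=X-3$. Then
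\begin{align*}
W={}&\tau^3+(3X^2+2X-1)\tau^2+(3X^4+4X^3-6X^2-12X-5)\tau\\
&+(X^4+8X^3+34X^2+112X+341)\sigma^2 .
\end{align*}

For $L$ we have
\begin{align*}
\bF&=\big[\sigma(X^2+5X+18)+\tau(X+\tfrac32)\big]\be+\big(\tau+X^2+\tfrac12X\big)Y,\\
\bG&=\big[\sigma(3X^2+9X-5)+3\tau X\big]\be+(3\tau+3X^2-8)Y .
\end{align*}
Hence
\begin{align*}
Z_L={}&9\tau^3+\big(27X^2-24X-\tfrac{135}2\big)\tau^2\\
&+\big(27X^4-48X^3-\tfrac{831}2X^2+2304X+4406\big)\tau\\
&+(9X^4+30X^3-249X^2+66X+6473)\sigma^2\\
={}&\tau(3\tau-23)^2+64(\tau+5\sigma)^2+\big(27X^2-24X+\tfrac{13}2\big)\tau^2\\
&+\Big[\tfrac13(9X^2-8X-111)^2+\big(\tfrac{1375}6X^2+1072X+1690\big)\Big]\tau\\
&+\Big[(3X^2+5X-55)^2+56(X^2+11X+33)\Big]\sigma^2 .
\end{align*}

For $D^2$ we have $\bF=[\sigma(X^2+4X+12)+\tau(X+1)]\be+(\tau+X^2)Y$. Hence
\begin{align*}
Z_D={}&\tau^3+(3X^2+2X-5)\tau^2+(3X^4+4X^3-22X^2+108X+122)\tau\\
&+(X^4+8X^3+22X^2+144X+655)\sigma^2\\
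={}&\tau(\tau-8)^2+(3\tau+10\sigma)^2+(3X^2+2X+2)\tau^2\\
&+\Big[\tfrac13(3X^2+2X-18)^2+\big(\tfrac{38}3X^2+72X+130\big)\Big]\tau\\
&+\Big[(X^2+4X-7)^2+20(X+5)^2+6\Big]\sigma^2 .
\end{align*}
In the two final expressions, every quadratic trinomial in $X$ which is not squared has negative discriminant.
\end{proof}

Our last result follows the method of Uhlenbeck and Viaclovsky \cite{UV}.

\begin{pro}\label{p:reg}
Every weak solution $w\in W^{3,2}(M)$ of \eqref{ELmu} is smooth.
\end{pro}

\begin{proof}
Let $1/q=1/2-\theta$ with $0\le\theta<1/6$. Take $v\in W^{3,q}$ and $\varphi\in W^{3,q'}$, and let $1\le i,k\le3$. By Sobolev's embedding, $\n^iv\in L^r$ with $1/r=i/6-\theta$, and $\n^k\varphi\in L^r$ with $1/r=k/6+\theta$.

Each term of $D\La(w)[\varphi]$ which is nonlinear in $w$ has the form $T*\n^iw*\n^k\varphi$, with $i+k\le5$ and $T\in L^{6/(6-i-k)}$. Split $T=T_1+T_2$, with $T_1$ small in this space and $T_2$ bounded. The sum of the bilinear forms $\int T_1*\n^iv*\n^k\varphi$ defines an operator $\mathcal T:W^{3,q}\to W^{-3,q}$ of small norm.

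Fix $\theta\in(0,1/6)$. If the $T_1$ are small enough, then $1-2c_0\D^3+\mathcal T$ is an isomorphism both for this $q$ and for $q=2$. By the equation, its value at $w$ consists of the terms with $T_2$, of $\cR(w)$, and of functions lying in every $L^r$. All of these belong to $W^{-3,q}$. By uniqueness in $W^{3,2}$, we get $w\in W^{3,q}$ for every $q<3$.

Now $\n^iw\in L^r$ whenever $1/r>(i-1)/6$. So the nonlinear part of $\La_k(w)$ lies in $L^r$ whenever $1/r>(4-k)/6$. It follows that $\D^3w\in W^{-3,q}$, and hence $w\in W^{3,q}$, for every $q<6$. Repeating this step gives $w\in W^{3,q}$ for every finite $q$. From then on $\D^3w\in W^{-2,q}$, and each further repetition gains one derivative.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).

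\bibitem{BJMR} L. Battaglia, A. Jevnikar, A. Malchiodi, D. Ruiz, \emph{A general existence result for the Toda system on compact surfaces}, Adv. Math. 285 (2015).

\bibitem{Br} T. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{BCY} T. Branson, S.-Y. A. Chang, P. Yang, \emph{Estimates and extremals for zeta function determinants on four-manifolds}, Comm. Math. Phys. 149 (1992).

\bibitem{BO1} T. Branson, B. {\O}rsted, \emph{Conformal indices of Riemannian manifolds}, Compositio Math. 60 (1986).

\bibitem{BO2} T. Branson, B. {\O}rsted, \emph{Conformal geometry and global invariants}, Differential Geom. Appl. 1 (1991).

\bibitem{BO3} T. Branson, B. {\O}rsted, \emph{Explicit functional determinants in four dimensions}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem{Case} J. S. Case, \emph{The Obata--V\'etois argument and its applications}, arXiv:2309.12431.

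\bibitem{CY} S.-Y. A. Chang, P. Yang, \emph{Extremal metrics of zeta function determinants on 4-manifolds}, Ann. of Math. 142 (1995).

\bibitem{CL} W. Chen, C. Li, \emph{Prescribing Gaussian curvatures on surfaces with conical singularities}, J. Geom. Anal. 1 (1991).

\bibitem{DM} Z. Djadli, A. Malchiodi, \emph{Existence of conformal metrics with constant $Q$-curvature}, Ann. of Math. 168 (2008).

\bibitem{DR} O. Druet, F. Robert, \emph{Bubbling phenomena for fourth-order four-dimensional PDEs with exponential growth}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{EM} P. Esposito, A. Malchiodi, \emph{Critical metrics for log-determinant functionals in conformal geometry}, arXiv:1906.08188.

\bibitem{Fo} L. Fontana, \emph{Sharp borderline Sobolev inequalities on compact Riemannian manifolds}, Comment. Math. Helv. 68 (1993).

\bibitem{Gi} P. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.

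\bibitem{GM} M. Gursky, A. Malchiodi, \emph{Non-uniqueness results for critical metrics of regularized determinants in four dimensions}, Comm. Math. Phys. 315 (2012).

\bibitem{LS} Y. Y. Li, I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994).

\bibitem{Mal} A. Malchiodi, \emph{Compactness of solutions to some geometric fourth-order equations}, J. Reine Angew. Math. 594 (2006).

\bibitem{Mar} L. Martinazzi, \emph{Concentration-compactness phenomena in the higher order Liouville's equation}, J. Funct. Anal. 256 (2009).

\bibitem{Mo} N. M. M{\o}ller, \emph{Extremal metrics for spectral functions of Dirac operators in even and odd dimensions}, arXiv:0705.3857.

\bibitem{Nd} C. B. Ndiaye, \emph{Constant $Q$-curvature metrics in arbitrary dimension}, J. Funct. Anal. 251 (2007).

\bibitem{OPS} B. Osgood, R. Phillips, P. Sarnak, \emph{Extremals of determinants of Laplacians}, J. Funct. Anal. 80 (1988).

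\bibitem{Pol} A. Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).

\bibitem{RS} D. B. Ray, I. M. Singer, \emph{$R$-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. 7 (1971).

\bibitem{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

\bibitem{UV} K. Uhlenbeck, J. Viaclovsky, \emph{Regularity of weak solutions to critical exponent variational equations}, Math. Res. Lett. 7 (2000).

\end{thebibliography}

\end{document}
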